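\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{enumerate}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem*{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
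\numberwithin{equation}{section}

\begin{document}

\title[Symplectic mapping class groups]{Symplectic mapping class groups of cluster manifolds and ADE Milnor fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the compactly supported symplectic mapping class group of a four dimensional Milnor fiber of type $D_n$, $E_6$, $E_7$ or $E_8$ is the Artin braid group of the same type. For every affine Looijenga interior, and hence for every exact symplectic cluster manifold of positive type, we prove that the symplectic Torelli group is the fundamental group of the complement of the root hyperplanes in the period domain, a pure affine Artin group. In all these cases the identity component of the symplectomorphism group is simply connected. The proof shows that the almost complex structures carrying a $(-2)$-curve form a $C^1$ arrangement modeled on a complex root arrangement, and then establishes a Lefschetz theorem for its complement.
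\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be a smooth complex affine surface, equipped with the symplectic form $\omega=dd^c\varphi$ of an exhausting strictly plurisubharmonic function. The weak homotopy type of its group $\Symp_c(M)$ of compactly supported symplectomorphisms does not depend on $\varphi$, see \S\ref{ss-stein}. A loop of deformations of $M$ which is trivialized at infinity has a monodromy in $\pi_0\Symp_c(M)$. For Calabi--Yau surfaces, mirror symmetry suggests that algebraic geometry accounts in this way for all symplectic mapping classes and for all relations between them.

We study this question for two classes of surfaces, which we call additive and multiplicative.
\begin{itemize}
\item[(a)] The Milnor fibers $\{f=1\}\subset\bC^3$, where $f$ is the weighted homogeneous equation of a singularity of type $D_n$, $E_6$, $E_7$ or $E_8$.
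\item[(m)] The \emph{affine Looijenga interiors}. These are the affine surfaces $X\setminus D$, where $X$ is a smooth projective rational surface and $D$ is a singular anticanonical curve with only nodes.
\end{itemize}
Up to completion, the second class contains the symplectic cluster manifolds $M_\cR$ of Groman and Varolgunes \cite{GV,locality} for all exact eigenray diagrams $\cR$ of positive type. This is explained in \S\ref{ss-cluster}.

In both cases $M$ has a holomorphic volume form $\Omega$ with simple poles at infinity, and the intersection form on $H_2(M;\bZ)$ is negative semidefinite. In case (a) it is definite, and we put $\cP=H^2(M;\bC)$. In case (m) its radical is generated by the class $F$ of a torus, and we put
$$\cP=\Big\{z\in H^2(M;\bC)\ \Big|\ z(F)=\int_F\Omega\Big\}.$$
We call $\cP$ the \emph{period domain}, and define
$$\cP^{reg}=\{z\in\cP\mid z(a)\neq0\text{ for all }a\in H_2(M;\bZ)\text{ with }a^2=-2\}.$$
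Up to a contractible factor this is the complement of a complexified root arrangement, of finite type in case (a) and of affine type in case (m). Its fundamental group is therefore a pure Artin group \cite{Brieskorn,Lek}. Finally, the \emph{symplectic Torelli group} $\cI(M)\subset\pi_0\Symp_c(M)$ is the kernel of the action on $H_2(M;\bZ)$.

\begin{theorem}\label{thm-main}
Let $M$ be as in (a) or (m). Then monodromy defines an isomorphism
$$\rho:\pi_1(\cP^{reg})\to\cI(M).$$
Moreover,
\begin{enumerate}
\item $\cI(M)$ is generated by squares of Dehn twists in vanishing cycles.
\item In case (m), $\cI(M)$ is trivial if $H_2(M;\bZ)$ has no class of square $-2$, and is not finitely generated otherwise.
\item The identity component of $\Symp_c(M)$ is simply connected.
\end{enumerate}
\end{theorem}

The quotient $\pi_0\Symp_c(M)/\cI(M)$ is a group of isometries of a semidefinite lattice with radical of rank at most one, so it is virtually abelian. For Milnor fibers it is the Weyl group, and we obtain the following.

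\begin{theorem}\label{thm-ADE}
Let $M$ be the Milnor fiber of type $D_n$, $E_6$, $E_7$ or $E_8$. The homomorphism from the Artin group of the same type to $\pi_0\Symp_c(M)$, sending the standard generators to the Dehn twists in a Dynkin configuration of vanishing cycles, is an isomorphism.
\end{theorem}

\begin{remark}
Examples in case (m) include the complement of a triangle of lines in a cubic surface, which has type $\widetilde D_4$, and the complements of an irreducible nodal anticanonical curve in del Pezzo surfaces of degree $3$, $2$, $1$, which have types $\widetilde E_6$, $\widetilde E_7$, $\widetilde E_8$. We make no claim about $\pi_k\Symp_c(M)$ for $k\geq2$, or about cluster manifolds which are not exact or not of positive type.
\end{remark}

\subsection{The construction}

We present $M$ as $X\setminus D$, where $X$ is the blow-up of a surface $\bar X$ at $m$ smooth points of an anticanonical curve $\bar D$, and $\bar X\setminus\bar D$ is $\bC\times\bC^*$ or $(\bC^*)^2$. The positions of the points are parametrized by $T=\bC^m$. Let $\cJ$ be the contractible space of almost complex structures on $\bar X$ which are tamed by a fixed K\"ahler form and are standard near $\bar D$. Each point of $\cJ\times T$ defines an almost complex structure on $X$. Let $\cU\subset\cJ\times T$ be the set where $M$ contains no closed holomorphic curve. Its intersection $T^{reg}$ with the algebraic slice $\{J_{st}\}\times T$ is homotopy equivalent to $\cP^{reg}$.

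Blowing down exceptional spheres in families shows that $\pi_1(\cU)$ is the Torelli group. The heart of the paper is then the following comparison.

\begin{theorem}\label{thm-lefschetz}
For a suitable presentation of $M$, we have $\pi_k(\cU,T^{reg})=0$ for $k=1,2$.
\end{theorem}

The suitable presentations are the \emph{triangular models} of Definition \ref{def-triangular}.

\subsection{Local computations}

The complement of $\cU$ is a union of sets $\Delta_\alpha$ indexed by the roots of a finite root system. On the algebraic slice they are the zero sets of periods. A general almost complex structure has no periods, and the following facts take their place.
\begin{itemize}
\item Each $\Delta_\alpha$ is given by the graph of a continuous function. See Proposition \ref{prop-graph}.
\item The derivative of a period still makes sense along a tree of $(-2)$-curves. This shows, with no gluing analysis, that in generic finite dimensional families the $\Delta_\alpha$ are $C^1$ submanifolds whose tangent spaces form a complex root arrangement. See Proposition \ref{prop-local}.
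\item The strata of complex codimension at most two submerge onto the parameter space of the family, with a uniform bound. This is where triangularity is used.
\end{itemize}
We have no such control of the deeper strata, and do not claim that $\cU\to\cJ$ is a fibration. Instead we construct a Morse function on the complement of the $\Delta_\alpha$ whose critical points away from the algebraic slice all lie near deeper strata. A Levi form estimate shows that they have index at least three.

\subsection{Relationship with other work}

\subsubsection{Earlier computations of symplectomorphism groups}
The group $\Symp_c$ was determined by Gromov for $\bC^2$ \cite{Gromov}, by Seidel for $T^*S^2$ \cite{SeidelS2}, by Wendl for $T^*T^2$ \cite{Wendl}, and by Evans for $\bC\times\bC^*$ \cite{Evans}. We use the last two results. The analogue of Theorem \ref{thm-ADE} in type $A_n$ is due to Evans \cite{Evans} and Wu \cite{Wu}, and rests on a fibration by conics. For closed rational surfaces with $c_1\cdot[\omega]>0$, Li, Li and Wu \cite{LLW} computed the Torelli group in types $A$ and $D$, and proved in general that it is generated by Dehn twists in Lagrangian spheres.

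The faithfulness of the categorical action of Artin groups by spherical twists is due to Khovanov and Seidel \cite{KS} in type $A$ and to Brav and Thomas \cite{BT} in types $D$ and $E$. Thus the main point of Theorem \ref{thm-ADE} is surjectivity, which to our knowledge was open. Our proof of injectivity uses no Floer theory and applies equally to affine types.

\subsubsection{Relation with mirror symmetry}
Groman and Varolgunes \cite{GV} construct a rigid analytic mirror of $M_\cR$ from relative symplectic cohomology; see \cite{Groman} for a later development. For exact $\cR$ they conjecture that it is the analytification of the algebraic mirror of Hacking and Keating \cite{HK1}. Hacking and Keating \cite{HK2} show that explicit symplectomorphisms generate the compactly supported autoequivalences of the wrapped Fukaya category. That leaves open the existence of further mapping classes which the category does not see. Theorem \ref{thm-main} determines the Torelli group itself. The space $\cP^{reg}$ is of the kind that appears on the mirror side as a space of central charges \cite{Bridgeland}. For certain K3 surfaces, infinite generation of the symplectic Torelli group was proved by Sheridan and Smith \cite{SS} and by Smirnov \cite{Smirnov}.

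\subsubsection{Sources of the method}
The passage from symplectomorphism groups to spaces of almost complex structures stratified by negative curves follows Kronheimer \cite{Kronheimer}, McDuff \cite{McDuff}, and Abreu and McDuff \cite{AM}. The index estimate in Section \ref{s-lefschetz} adapts the Morse theoretic proofs of Lefschetz theorems \cite{AF,GM}.

\subsection{Outline}
Section \ref{s-pairs} constructs triangular models. In Section \ref{s-acs} we define the monodromy and relate $\Symp_c(M)$ to $\cU$. The sets $\Delta_\alpha$ are studied globally in Section \ref{s-disc1} and infinitesimally in Section \ref{s-disc2}. Section \ref{s-lefschetz} proves Theorem \ref{thm-lefschetz}, and Section \ref{s-proofs} deduces Theorems \ref{thm-main} and \ref{thm-ADE}. The last section lists some open questions.

\section{Some geometry of anticanonical pairs}\label{s-pairs}

\subsection{Models and periods}\label{ss-models}

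Let $X$ be a smooth projective rational surface with a reduced singular anticanonical curve $D=\sum D_j$ such that $M=X\setminus D$ is affine. Then $D$ is connected and supports an ample divisor $A=\sum a_jD_j$ with all $a_j>0$ \cite[Chapter II]{Hartshorne}. We identify $H_2(X)$ with $H^2(X)$ and set
$$Q=\{\gamma\in H_2(X;\bZ)\mid\gamma\cdot D_j=0\text{ for all }j\},\qquad \Phi=\{\alpha\in Q\mid\alpha^2=-2\}.$$
The lattice $Q$ is negative definite by the Hodge index theorem, and it is even because it is orthogonal to $K_X$. So $\Phi$ is a finite simply laced root system. A $(-1)$-curve is \emph{interior} if it is not a component of $D$. A \emph{corner blow-up} is a blow-up at a node of $D$, with the exceptional curve added to $D$. It changes neither $M$ nor $Q$.

\begin{definition}\label{def-triangular}
A collection $E_1,\dots,E_m$ of disjoint interior $(-1)$-curves is \emph{triangular} if
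\begin{enumerate}
\item for every $\alpha\in\Phi$ there is an $i$ with $\alpha\cdot E_i=\pm1$, and
\item every plane spanned by two roots contains roots $\alpha,\beta$ such that $\alpha\cdot E_i=\pm1$ and $\beta\cdot E_i=0$ for some $i$.
\end{enumerate}
It is a \emph{triangular model} if in addition $b_2(X)\geq3$ and the pair $(\bar X,\bar D)$ obtained by contracting the $E_i$ is either toric or one of the two pairs of \S\ref{ss-ADE-models}.
\end{definition}

Suppose such a model is given. Then $V=\bar X\setminus\bar D$ is $(\bC^*)^2$ or $\bC\times\bC^*$. Let $\Omega$ be a two-form on $\bar X$ with polar divisor $\bar D$, and let $G_i$ be the component of the smooth locus of $\bar D$ containing the image of $E_i$. Integrating the residue of $\Omega$ identifies $G_i$ with $\bC/\Lambda_i$, where $\Lambda_i$ is infinite cyclic in the toric case and zero otherwise.

For $p=(p_1,\dots,p_m)\in T:=\bC^m$, let $X_p$ be obtained by blowing up successively the points of the proper transform of $\bar D$ with coordinates $p_1,\dots,p_m$. The points may coincide. We write $E_i$ also for the class of the total transform of the $i$th exceptional curve, and $o\in T$ for a point with $X_o=X$.

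The $X_p$ form a smooth proper family over $T$ containing $D\times T$. We fix a smooth trivialization which is the identity on $D$, is complex linear along $D$, and comes from $\bar X\times T$ near the singular points of $D$. One is obtained by patching the horizontal lifts of local holomorphic trivializations, since these all agree along $D\times T$. We thus get complex structures $J_p$ on $X$ which agree with $J_o$ on $TX|_D$.

The form $\Omega$ pulls back to a $J_p$-holomorphic volume form $\Omega_p$ on $M$. There is an exact sequence
$$0\to H^1(D;\bZ)\to H_2(M;\bZ)\to Q\to0.$$
In the toric case the first group is generated by the tube $F$ over an essential circle in any $G_i$. Otherwise it vanishes. If $a\in H_2(M;\bZ)$ maps to $\alpha\in Q$, the usual residue computation \cite{Looijenga,Friedman} gives
\begin{equation}\label{eq-period}
\int_a\Omega_p=\pm2\pi\sqrt{-1}\,\sum_i(\alpha\cdot E_i)\,p_i+\mathrm{const}.
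\end{equation}
The $E_i$ and $D_j$ generate $H_2(X;\bZ)$. Hence the period map $T\to\cP$ is an affine surjection. We define $T^{reg}$ to be the preimage of $\cP^{reg}$, so that $T^{reg}\to\cP^{reg}$ is a homotopy equivalence.

\subsection{Triangular models for Looijenga interiors}

\begin{lemma}\label{lem-numerical}
Disjoint interior $(-1)$-curves $E_i$ are triangular in each of the following cases.
\begin{enumerate}
\item We have $|\alpha\cdot E_i|\leq1$ for all $\alpha\in\Phi$ and all $i$, and the $E_i$ and $D_j$ generate a subgroup of odd index in $H_2(X;\bZ)$.
\item $X$ is a del Pezzo surface and the $E_i$ are the interior exceptional curves of a birational morphism $X\to\bP^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Define the support of $\alpha$ to be $\{i\mid\alpha\cdot E_i\neq0\}$. It is not empty. Suppose that $\alpha\neq\pm\beta$ have the same support. Then $\alpha+\beta$ pairs evenly with a subgroup of odd index, so by unimodularity $(\alpha+\beta)/2\in Q$. Its square lies strictly between $-2$ and $0$, which is impossible. So the supports differ, as required.

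(2) Let $e_i$ be all the exceptional curves and $H$ the class of a line. Up to sign a root is one of
$$e_i-e_j,\quad H-e_i-e_j-e_k,\quad 2H-e_{i_1}-\dots-e_{i_6},\quad 3H-e_i-(e_1+\dots+e_8).$$
The $E_i$ and $D_j$ generate a subgroup containing $3H$ and all $e_i$. So (1) applies unless $K_X^2=1$. In that case $D$ is irreducible and all $e_i$ are interior. Roots of the first three kinds are determined up to sign by their supports, and each has at least two vanishing coefficients. A root of the fourth kind has only one coefficient different from $\pm1$, and the plane spanned by two such roots contains one of the first kind. The two conditions follow.
\end{proof}

\begin{proposition}\label{prop-model}
Every affine Looijenga interior has a triangular model.
\end{proposition}

\begin{proof}
We repeatedly use that $M$ contains no compact curve. In particular, if $X$ is obtained from another pair by blowing up smooth points of its boundary, then no interior $(-1)$-curve of that pair passes through one of the points.

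It suffices to find a triangular collection after corner blow-ups. Indeed, we can contract it and apply \cite[Proposition 1.3]{GHK1}, according to which every Looijenga pair becomes, after corner blow-ups, an iterated blow-up of a toric pair at smooth boundary points. Enlarging a triangular collection keeps it triangular.

We argue by induction on $b_2(X)$, and may assume $\Phi\neq\emptyset$. Let $t>0$ be maximal such that $N=A+tK_X$ is nef. Then $t$ is rational, $N$ is orthogonal to $\Phi$, and every curve with $N\cdot C=0$ has $K_X\cdot C<0$. By the minimal model theory of surfaces there are three cases.

\emph{Case 1: $N^2>0$.} The curves orthogonal to $N$ form a nonempty set of disjoint $(-1)$-curves $e_1,\dots,e_k$. Contracting them gives a Looijenga pair $(X',D')$ with affine interior. Let $\alpha$ be a root with $\alpha\cdot e_j>0$. Since $N^\perp$ is negative definite, $\alpha\cdot e_j=1$. The class $e=\alpha+e_j$ satisfies $e^2=K_X\cdot e=-1$ and $A\cdot(K_X-e)<0$, so it is effective by Riemann--Roch. As $N\cdot e=0$, it is one of the $e_l$. Thus every root either comes from $X'$ or is a difference $e_l-e_j$. In the latter case both curves are interior, as they pair nontrivially with an element of $Q$. The interior $e_j$, together with a triangular collection for $(X',D')$, are therefore triangular.

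\emph{Case 2: $N=0$.} Then $X$ is a del Pezzo surface. If it is $\bP^1\times\bP^1$ we make one corner blow-up, which gives another del Pezzo surface. Now apply Lemma \ref{lem-numerical}(2).

\emph{Case 3: $N$ is a multiple of the fiber class $f$ of a conic bundle.} After corner blow-ups, the horizontal part of $D$ consists of two disjoint sections or of a smooth bisection. The rest of $D$ consists of two chains or one chain respectively, each contained in a fiber, which we call special. We contract vertical curves to reach a Hirzebruch surface $\bF_k$. In each special fiber we keep a component of $D$ meeting the horizontal part, which is possible because it has multiplicity one. The contracted curves not in $D$ are disjoint interior $(-1)$-curves $E_i$. Since $f^\perp$ is negative semidefinite, $|\alpha\cdot E_i|\leq1$ for all roots. In the case of two sections the image of $D$ contains a section and a fiber, so Lemma \ref{lem-numerical}(1) applies.

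In the other case the image of $D$ is a bisection plus a fiber. The bisection has intersection $1-k$ with the minimal section, so $k\leq1$. In terms of the total exceptional classes $e_i$ over $\bF_k$, a root has the form $df\pm e_i\pm e_j$, and orthogonality to $K_X$ gives $|d|\leq1$. The same description before the corner blow-ups shows that the conic bundle has at least two singular fibers. One of them is not special, and contracting its other component changes the parity of $k$. So we may take $k=1$. The negative section then lifts to a further interior $(-1)$-curve $E_0$, disjoint from the others, with $\alpha\cdot E_0=d$. After adding it, Lemma \ref{lem-numerical}(1) applies.
\end{proof}

\subsection{Triangular models for Milnor fibers}\label{ss-ADE-models}

We use the classical simultaneous resolutions, see \cite{Tyurina,KM}.

In type $E_n$ the Milnor fiber is the complement of a cuspidal anticanonical curve in a del Pezzo surface of degree $9-n$. So it is obtained by blowing up $n$ smooth points of a cuspidal plane cubic, and the exceptional curves are triangular by Lemma \ref{lem-numerical}(2). Blow up the cusp, and then the point where the exceptional curve is tangent to the cubic. Adding both exceptional curves to $D$ keeps it reduced and anticanonical, and the cuspidal tangent line becomes an interior $(-1)$-curve $E_0$. Contracting $E_0,E_1,\dots,E_n$ gives our first pair: $\bar X=\bF_2$, with $\bar D$ the union of the negative section, a section of square $4$, and the fiber through their common point. Here $V\cong\bC\times\bC^*$.

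In type $D_n$ the semiuniversal deformation, after base change, is
$$x^2+zy^2+2\gamma y=\frac{\prod_i(z+t_i^2)-\gamma^2}{z},\qquad\gamma=t_1\cdots t_n.$$
Closing up the fibers of $z$ gives a conic bundle. The curve at infinity is a bisection with coordinate $t=x/y$, on which $z=-t^2$, and the surface is the blow-up of a $\bP^1$-bundle at the points $t=t_i$. Equivalently, we start from our second pair, $\bar X=\bP^2$ with $\bar D$ a conic and a tangent line, and blow up one point of the line and $n$ points of the conic. Again $V\cong\bC\times\bC^*$. The roots are $E_i-E_j$ and $\pm(H-E_0-E_i-E_j)$ for $i,j\geq1$, so Lemma \ref{lem-numerical}(1) applies.

In both cases the additive group acts on the pair, transitively on the possible positions of the point under $E_0$. This parameter is therefore inessential, and the classical result reads as follows. \emph{Let $W$ be the Weyl group. After their compact curves are contracted, the surfaces $X_p\setminus D$ form the pullback of the semiuniversal deformation under $T\to\cP\to\cP/W$.}

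\subsection{Symplectic cluster manifolds}\label{ss-cluster}

An eigenray diagram $\cR$ determines a nodal Lagrangian torus fibration $\pi_\cR:M_\cR\to B_\cR$ \cite{locality}. It is exact if the lines containing its rays pass through a common point $0$. We take the rays to point away from $0$, as nodal slides allow. We say that $\cR$ has \emph{positive type} if $B_\cR$ contains a compact convex rational polygon $P$, with at least one vertex, whose interior contains $0$ and all the nodes.

\begin{lemma}\label{lem-cluster}
If $\cR$ is exact and of positive type, then $M_\cR$ is the Liouville completion of an affine Looijenga interior $M$. In particular $\Symp_c(M)\to\Symp_c(M_\cR)$ is a weak equivalence.
\end{lemma}

\begin{proof}
Cutting corners and moving edges, we may assume that $P$ is Delzant and that the affine distances $a_j$ from $0$ to its edges are rational. The Euler vector field shows that $M_\cR$ is the completion of $\pi_\cR^{-1}(P)$. Boundary reduction along $\partial P$ gives a closed symplectic manifold $(X,\omega)$ with an anticanonical cycle $D$ of orthogonally crossing symplectic spheres, and $[\omega]=\sum a_jD_j$.

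By Li and Mak \cite{LM} this pair is deformation equivalent to a complex Looijenga pair. We can choose the latter to have no compact curve in its interior \cite{GHK2}. Then $\sum a_jD_j$ is ample by Nakai's criterion, and we represent it by a K\"ahler form for which the crossings are orthogonal. Cohomologous symplectic forms on a rational surface are diffeomorphic \cite{LL}. Two orthogonal anticanonical cycles in a symplectic rational surface which are matched by an isometry of $H^2$ preserving $[\omega]$ are related by a symplectomorphism \cite[\S2.1]{LMN}. So the two pairs are symplectomorphic. For the last assertion, conjugate by the Liouville flow.
\end{proof}

From now on we fix $M$ as in (a) or (m), together with a triangular model.

\section{Spaces of almost complex structures}\label{s-acs}

Spaces of compactly supported objects carry the direct limit topology. An almost complex structure is \emph{tame} if some symplectic form tames it. For the basic properties of holomorphic curves in dimension four we refer to \cite{MS}.

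\subsection{Stein surfaces}\label{ss-stein}

Let $U$ be a Stein surface with $\omega=dd^c\varphi$. Let $\cS(U)$ be the space of symplectic forms $\omega+d\beta$ with $\beta$ compactly supported. Let $\cA_c(U)$ be the space of almost complex structures which agree with the given one outside a compact set and are tamed by some exact symplectic form.

\begin{lemma}\label{lem-stein}
Every $J\in\cA_c(U)$ is tamed by a form in $\cS(U)$.
\end{lemma}

\begin{proof}
Suppose that $d\lambda$ tames $J$ and that $J$ is standard on $\{\varphi\geq c\}$. Let $\kappa$ be a convex function which vanishes exactly on $(-\infty,c]$ and has slope $1$ on $[c+1,\infty)$. Let $\chi$ be a compactly supported function equal to $1$ on $\{\varphi\leq c+1\}$. Then $dd^c\kappa(\varphi)+\delta\,d(\chi\lambda)$ is the required form for small $\delta>0$.
\end{proof}

Note that the proof uses $\varphi$ only outside a compact set. The forms taming a given $J$ form a convex set, and the structures tamed by a given form are a contractible set. So $\cS(U)$ and $\cA_c(U)$ are weakly equivalent, compatibly with the action of $\Diff_c(U)$. By Moser's theorem we get a homotopy fiber sequence
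\begin{equation}\label{eq-fiber}
\Symp_c(U)\to\Diff_c(U)\to\cA_c(U).
\end{equation}
The second map does not involve $\varphi$, so neither does the weak homotopy type of $\Symp_c(U)$.

\begin{theorem}[Wendl \cite{Wendl}, Evans \cite{Evans}]\label{thm-base}
The groups $\Symp_c((\bC^*)^2)$ and $\Symp_c(\bC\times\bC^*)$ are weakly contractible.
\end{theorem}

On $M$ we use the restriction of a K\"ahler form $\omega$ on $X$ in the class $A$. On $V$ we use the restriction of a K\"ahler form $\bar\omega$ on $\bar X$ in the class of the pushforward of $A$. Both have exhausting potentials.

\subsection{Internal and exceptional curves}

An almost complex structure on $X$ is \emph{admissible} if it is tame and agrees with $J_o$ on $TX|_D$. In this subsection $J$ is connected to $J_o$ by a path of admissible structures. A $J$-\emph{divisor} is a combination of closed irreducible $J$-curves with nonnegative integer coefficients. A curve is \emph{internal} if it is disjoint from $D$.

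\begin{lemma}\label{lem-internal}
A $J$-divisor whose class lies in $Q$ has only internal components. The irreducible internal curves are embedded $(-2)$-spheres, and they form a disjoint union of ADE configurations.
\end{lemma}

\begin{proof}
Let $Z$ be the part of the divisor supported on $D$. Positivity of intersections gives $Z\cdot D_j\leq0$ for all $j$. So $A\cdot Z\leq0$ and $Z=0$. The remaining components then miss $D$. An irreducible internal curve has $c_1=0$ and negative square, so it is an embedded $(-2)$-sphere by adjunction. The last claim holds because $Q$ is negative definite.
\end{proof}

In particular, a root in the lattice spanned by the internal curves is, up to sign, the class of a unique $J$-divisor, and that divisor is connected.

\begin{lemma}\label{lem-exceptional}
If $J$ has no internal curves, the class $E$ of any interior $(-1)$-curve of $X$ is represented by a unique embedded $J$-sphere.
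\end{lemma}

\begin{proof}
The Gromov--Witten invariant of $E$ is nonzero, so $E$ is represented by a $J$-divisor whose components are spheres. Since $E^2=-1$ and $E\cdot D_j\geq0$, some component $C\not\subset D$ has $E\cdot C<0$. It is not internal, so $c_1(C)\geq1$. We can perturb $C$ to an immersed sphere holomorphic for a nearby structure \cite[Appendix E]{MS}, and this sphere is regular \cite{HLS}. So for some generic nearby structure both $[C]$ and $E$ have simple representatives. Positivity of intersections forces $[C]=E$. Adjunction gives embeddedness, and $E^2<0$ gives uniqueness.
\end{proof}

\subsection{The monodromy}

Let $\cA$ be the space of admissible structures tamed by a symplectic form on $X$ which is exact on $M$. By Lemma \ref{lem-stein} it contains $\cA_c(M)$. The inclusion is a weak equivalence: a compact family in $\cA$ can be made equal to $J_o$ near $D$ by a $C^0$-small homotopy, and this preserves taming.

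Let $\cJ$ be the space of $\bar\omega$-tame structures on $\bar X$ which equal the standard one $J_{st}$ near $\bar D$. A point $x=(J,p)\in\cJ\times T$ gives an almost complex structure on $X_p$, and hence a structure $J_x$ on $X$. It is admissible, being tamed by the pullback of $\bar\omega$ plus a small K\"ahler form of $X_p$. Let $Q(x)\subset Q$ be the lattice spanned by its internal curves, and set
$$\Phi(x)=\Phi\cap Q(x),\qquad\Delta_\alpha=\{x\mid\alpha\in\Phi(x)\},\qquad\cU=(\cJ\times T)\setminus\bigcup_{\alpha\in\Phi}\Delta_\alpha.$$
Each $\Delta_\alpha=\Delta_{-\alpha}$ is closed, by Gromov compactness and Lemma \ref{lem-internal}.

\begin{proposition}\label{prop-tame}
If $x\in\cU$ then $J_x\in\cA$.
\end{proposition}

\begin{proof}
We first show that the interior $(-1)$-curves of $X$ generate the vector space $H^2(X;\bR)/\langle D_j\rangle$ as a convex cone. If not, some nonzero $\gamma\in Q\otimes\bR$ is nonnegative on all of them. As $\gamma^2<0$, there is a maximal $t>0$ with $N=A+t\gamma$ nef, and $N$ vanishes on an extremal ray $R$ of the closed cone of curves. Since $N\cdot D_j>0$, no $D_j$ spans $R$. Hence $D_j\cdot R\geq0$ for all $j$, and $A\cdot R>0$ gives $K_X\cdot R<0$. By the cone theorem and $b_2(X)\geq3$, the ray is spanned by a $(-1)$-curve. This curve is interior, so $N$ is positive on it, a contradiction.

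Call a two-form semipositive if it is nonnegative on $J_x$-complex lines. It now suffices to find, for each interior $(-1)$-curve $E$, a closed semipositive form in a class $E+kA$. Adding a positive combination of these to a taming form gives a taming form whose class lies in $\langle D_j\rangle$.

On $X_p$ the divisor $A$ is ample on its own support. So a multiple of it defines a morphism which is an embedding near $D$ \cite[Chapter III]{Hartshorne}. This gives a strictly plurisubharmonic function $\varphi=-\log\|s_A\|$ on a punctured neighborhood of $D$, where $s_A$ is the section cutting out $A$. With $\kappa$ as in Lemma \ref{lem-stein} and $c$ large, a multiple of $dd^c\kappa(\varphi)$ extends to a semipositive form $\omega_A$ in the class $A$ which is positive near $D$.

By Lemma \ref{lem-exceptional}, $E$ is represented by an embedded $J_x$-sphere. Remove from it a small disc around its intersection with $D$, inside the region where $\omega_A$ is positive. A neighborhood of the remaining disc is foliated by $J_x$-curves. To see this, cap off a neighborhood abstractly so as to obtain an embedded holomorphic sphere with trivial normal bundle, whose deformations foliate a neighborhood \cite{HLS,MS}. Choose a Thom form $\tau$ for $E$, with small support, which along the remaining disc is the pullback of a nonnegative two-form on the leaf space. Then $\tau+k\omega_A$ is semipositive for large $k$.
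\end{proof}

For $p\in T^{reg}$ there is no internal $J_p$-curve, because it would have zero period. Thus $T^{reg}\subset\cU$. Using \eqref{eq-fiber} we define the monodromy as the composition
$$\rho:\pi_1(\cP^{reg})\cong\pi_1(T^{reg})\to\pi_1(\cA)\to\pi_0\Symp_c(M).$$
This is symplectic parallel transport in the family $X_p\setminus D$, made compactly supported by means of a trivialization at infinity which extends over all of $T$. Its image consists of smoothly trivial classes, so it lies in $\cI(M)$.

\subsection{Blowing down in families}

\begin{proposition}\label{prop-lift}
Let $S$ be a closed disc of dimension $1$ or $2$, and let $I_s\in\cA$ be a family parametrized by $S$. Suppose that over $\partial S$ we have $I_s=\psi_{s*}J_{p(s)}$, where $p(s)\in T^{reg}$ and $\psi_s\in\Diff_c(M)$ acts trivially on $H_2(M;\bZ)$. Suppose that $(\psi_s,p(s))=(\mathrm{id},o)$ at one boundary point and, if $\dim S=1$, that $p(s)=o$ at the other. Then $\psi$ and $p$ extend to maps $\psi:S\to\Diff_c(M)$ and $x:S\to\cU$ such that $I_s$ is homotopic to $\psi_{s*}J_{x(s)}$ relative to $\partial S$.
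\end{proposition}

\begin{proof}
We may take all families to be smooth. Choose forms $\omega_s$ taming $I_s$ which are exact on $M$.

\emph{Step 1: the points.} Let $\psi\in\Diff_c(M)$ act trivially on $H_2(M;\bZ)$. We claim that the compact cycle $\psi(E_i)-E_i$ vanishes in $H_2(M;\bZ)$. The locally finite class of $E_i$ pairs trivially with the radical of $H_2(M)$, since the tube $F$ can be chosen disjoint from $E_i$. So it is the image of a class $y\in H_2(M;\bQ)$, and our cycle is rationally $\psi_*y-y=0$. The group $H_2(M;\bZ)$ has no torsion, which proves the claim.

Since $\omega_s$ is exact on $M$, the structure $I_s$ has no internal curves. By Lemma \ref{lem-exceptional} and automatic transversality, the classes $E_i$ are represented by smooth families of disjoint embedded $I_s$-spheres $E_i(s)$. Each meets $D$ transversely at one point of $G_i$. By the claim, over $\partial S$ they are the images under $\psi_s$ of the exceptional curves of $J_{p(s)}$. The intersection points thus give a map $S\to\prod G_i$ extending the projection of $p$.

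This map lifts to $p:S\to T$ extending the given lift. When $\dim S=2$ this is automatic. When $\dim S=1$, the chain swept out by $E_i(s)$ shows that the tube over the loop $E_i(s)\cap D$ is homologous in $M$ to $\psi_1(E_i)-E_i$, which is zero. So the loop is contractible in $G_i$.

\emph{Step 2: a neighborhood of the curves.} Let $\cG$ be the group of diffeomorphisms of $X$ which are the identity on $D$ and near its singular points, are complex linear along $D$, and induce the identity on the normal bundle of $D$. It acts on $\cA$. Linear interpolation near $D$ shows that $\Diff_c(M)\subset\cG$ is a weak equivalence, so it is enough to extend $\psi$ with values in $\cG$.

The points of $\bar D$ given by $p(s)$ are distinct, so $J_{p(s)}$ has disjoint exceptional curves $E_i'(s)$. We extend $\psi_s$ over $S$ as a family of germs of diffeomorphisms from $D\cup\bigcup E_i'(s)$ to $D\cup\bigcup E_i(s)$. We require the conditions defining $\cG$ along $D$, and that $\omega_s$ tame $\psi_{s*}J_{p(s)}$ along each $E_i(s)$. The extension exists because each of the following successive choices ranges over a nonempty contractible space.
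\begin{itemize}
\item The germ along $D$. The tangent lines of $E_i'(s)$ and $E_i(s)$ at $p_i(s)$ are complex and transverse to $D$, so a unique complex linear shear takes one to the other. The remaining choice is that of a tubular neighborhood.
\item The diffeomorphism $E_i'(s)\to E_i(s)$. It is prescribed near one point, so Smale's theorem on the disc applies.
\item The oriented isomorphism of normal bundles. It is prescribed near one point, both bundles have degree $-1$, and $\Omega^2GL_2^+(\bR)$ is contractible.
\item The off-diagonal part of the derivative along $E_i'(s)$. The structure $\psi_{s*}J_{p(s)}$ is an affine function of it, so taming is a convex condition. It holds when a complex normal line is sent to the $\omega_s$-orthogonal of $E_i(s)$, and it already holds near $p_i(s)$.
\item The germ along $E_i'(s)$ with this derivative.
\end{itemize}
After a homotopy through admissible $\omega_s$-tame structures, constant over $\partial S$, we have $I_s=\psi_{s*}J_{p(s)}$ near $D\cup\bigcup E_i(s)$.

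\emph{Step 3: the complement.} The manifolds $V_s=M\setminus\bigcup E_i(s)$, with the structures $I_s$, are now identified with $(V,J_{st})$ outside compact sets. They are tamed by the exact forms $\omega_s$. The proof of Lemma \ref{lem-stein} gives taming forms with primitives that are standard at infinity. By convexity we can take these forms to be $\psi_{s*}\bar\omega$ over $\partial S$. By Moser's theorem the $V_s$ form a bundle with structure group $\Symp_c(V)$, trivialized over $\partial S$. By Theorem \ref{thm-base} the trivialization extends to symplectomorphisms $\psi_s:V\to V_s$. They agree at infinity with the germs of Step 2, and so define elements of $\cG$. We set $x(s)=(\psi_s^*I_s,p(s))$. It lies in $\cU$ because $I_s$ has no internal curves.
\end{proof}

\section{Analysis of the discriminant I}\label{s-disc1}

\begin{proposition}\label{prop-graph}
Let $\alpha\in\Phi$.
\begin{enumerate}
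\item If $\alpha\cdot E_i=0$, then $\Delta_\alpha$ is invariant under changes of $p_i$.
\item If $\alpha\cdot E_i=\pm1$, then $\Delta_\alpha=\{p_i\in g+\Lambda_i\}$, where $g$ is a continuous function of $J$ and of the $p_j$ with $j\neq i$.
\item The intersection of $\Delta_\alpha$ with $\{J_{st}\}\times T$ is the union of the hyperplanes $\int_a\Omega_p=0$ over all lifts $a\in H_2(M;\bZ)$ of $\alpha$.
\end{enumerate}
\end{proposition}

\begin{proof}
Reordering the blow-ups only permutes the classes $E_j$ belonging to coincident points. Such a permutation is a product of reflections in internal curves, so it preserves $Q(x)$. We may therefore blow up $p_i$ last. Let $X'$ be the almost complex surface before this blow-up and $D'=\sum D_j'$ its boundary. They do not depend on $p_i$, and $E_i$ is an irreducible curve.

If $\alpha\cdot E_i=0$, an internal divisor in the class $\pm\alpha$ misses $E_i$. So it is the same thing as a divisor in that class in $X'\setminus D'$. This proves (1).

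Now let $\alpha\cdot E_i=1$, and number the components so that $p_i\in D_1'$. The class $e=\alpha+E_i$ comes from $X'$. It satisfies $e^2=-1$, $e\cdot D'_1=1$, and $e\cdot D_j'=0$ for $j\neq1$.

\emph{No divisor in the class $e$ has a component in $D'$.} Let $Z=\sum z_jD_j'$ be the part supported on $D'$, so that $Z\cdot D_j'\leq e\cdot D_j'$. If $z_1\geq1$, the divisor $\sum z_jD_j$ on $X$ has nonpositive intersection with every $D_j$, contradicting the ampleness of $A$. If $z_1=0$ and $Z\neq0$, write $D'=D^++D^-$ with $D^+$ the support of $Z$. The number $D^+\cdot D^-=c_1\cdot D^+-(D^+)^2$ is even, and it is positive because $D'$ is connected. So $Z\cdot D^-\geq2>e\cdot D^-$, again a contradiction.

Thus a divisor in the class $e$ has the form $C+R$, where $R$ misses $D'$ and $C$ is irreducible and meets $D'$ transversely at a single point of $G_i$.

\emph{The curve $C$ is unique.} Suppose $C+R$ and $C'+R'$ are two such divisors with $C\neq C'$. Cancelling the common part of $R$ and $R'$ gives two divisors without common components in one class $w$, so $w^2\geq0$. On $X$ the class $w-E_i$ is a nonzero element of $Q$ of square $w^2-1\geq-1$. This is impossible in an even negative definite lattice.

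\emph{Such a divisor exists.} Consider first the algebraic surface obtained by contracting $E_i$ in $X_o$. The pushforward of $A$ is ample and has negative intersection with $K-e$, so $e$ is effective by Riemann--Roch. There are no internal curves, so by the above $e$ is the class of a $(-1)$-curve. Its Gromov--Witten invariant is nonzero, which gives a divisor on every $X'$.

Let $g$ be the point $C\cap D'$. It is continuous by Gromov compactness and uniqueness, and it lifts to $\bC$ since its domain is contractible. If $p_i=g$ in $G_i$, the proper transform of $C+R$ is an internal divisor in the class $\alpha$. Conversely, suppose $\alpha\in\Phi(x)$. Since $\alpha\cdot E_i>0$, it is $\alpha$ rather than $-\alpha$ which is represented by an internal divisor. Its image in $X'$ has class $e$ and passes through $p_i$, so $p_i=g$. This proves (2).

For (3), the first set is contained in the second because holomorphic curves have zero period. By (2) and \eqref{eq-period}, each meets every line in the $p_i$ direction in one coset of $\Lambda_i$. So they are equal.
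\end{proof}

\section{Analysis of the discriminant II}\label{s-disc2}

\subsection{A substitute for the derivative of a period}

Consider an almost complex four-manifold with a nowhere vanishing $(2,0)$-form $\Omega$. There are unique $(0,1)$-forms $\mu,\nu$ with
$$d\Omega=\mu\wedge\Omega+\overline{\nu\wedge\Omega}.$$
Let $u$ be a holomorphic map from a connected nodal curve of genus zero. We call a continuous complex valued function $f$ on the domain \emph{parallel} if on each component
\begin{equation}\label{eq-parallel}
\bar\partial f+f\,u^*\mu+\bar f\,u^*\nu=0.
\end{equation}
On a sphere this is a real linear Cauchy--Riemann equation of index $2$ on a line bundle of degree zero. By the similarity principle a nonzero solution has no zeros. Since the domain is a tree of spheres, evaluation at any point identifies the real vector space $\cV_u$ of parallel functions with $\bC$. In particular, a parallel function on a multiple cover is pulled back from the underlying simple curve.

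For $J\in\cJ$ we use the $(2,0)$-part $\Omega_J$ of $\Omega$ with respect to $J$. It is nowhere zero on $V$: otherwise $J=-J_{st}$ on some nonzero vector, although both are tamed by $\bar\omega$. It equals $\Omega$ near $\bar D$. So it lifts to a nowhere vanishing $J_x$-$(2,0)$-form $\Omega_x$ on $M$, and $\mu,\nu$ extend by zero to $\bar X$ and to $X$. Thus \eqref{eq-parallel} also makes sense for curves which meet the boundary.

\begin{lemma}\label{lem-compact}
Consider a convergent sequence of these data on $\bar X$ or on $X$. Let $u_n$ be genus zero stable maps of bounded area, and let $f_n\in\cV_{u_n}$ satisfy $\max|f_n|=1$. Then a subsequence of $(u_n,f_n)$ converges in the sense of Gromov to a pair $(u,f)$ with $f$ parallel and nowhere zero.
\end{lemma}

\begin{proof}
On the product with $\bC$, with coordinate $f$, consider the almost complex structure
$$(v,\zeta)\mapsto\Big(Jv,\ \sqrt{-1}\,\big(\zeta+2f\mu(v)+2\bar f\nu(v)\big)\Big).$$
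A map $(u,f)$ is holomorphic for it exactly when $u$ is holomorphic and $f$ is parallel. On $\{|f|\leq2\}$ it is tamed by the area form of $\bC$ plus a large multiple of a taming form of the first factor. The maps $(u_n,f_n)$ have bounded area and stay in $\{|f|\leq1\}$, so Gromov compactness applies. The limit has $\max|f|=1$, and hence no zeros.
\end{proof}

It follows that for a compact family of data and a given area bound there is a constant $C$ such that
\begin{equation}\label{eq-harnack}
\max|f|\leq C\min|f|\quad\text{for all parallel }f.
\end{equation}

Now let $u_s$ be a smooth family of $J_s$-holomorphic spheres, and let $\Omega_s$ be of type $(2,0)$ for $J_s$. Write $\xi=\dot u$ and $\theta=u^*\iota_\xi\Omega$, which is a $(1,0)$-form on the domain. Differentiating $u_s^*\Omega_s=0$ gives
\begin{equation}\label{eq-linearized}
d\theta-u^*\mu\wedge\theta-\overline{u^*\nu\wedge\theta}=-u^*\dot\Omega.
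\end{equation}
If $f$ is parallel, the real part of $f$ times the left side equals $d\re(f\theta)$. Therefore
\begin{equation}\label{eq-stokes}
d\re(f\theta)=-\re(f\,u^*\dot\Omega).
\end{equation}

\subsection{Regular families}

By a \emph{family} we mean a smooth map $b\mapsto J_b$ from a Euclidean space $B$ to $\cJ$ such that $J_b=J_{st}$ unless $b$ lies in a bounded annulus $3<|b|<R_0$. All $J_b$ are then standard outside some relatively compact open set $O\subset V$. We put $Y=B\times T$, and keep the notation $J_x$, $\Phi(x)$, $\Delta_\alpha$ for the pullbacks to $Y$.

For $x\in Y$ and an irreducible internal $J_x$-curve $C$, define
$$\ell_C:T_xY\to\cV_C^*,\qquad\ell_C(v)(f)=\re\int_Cf\,\partial_v\Omega_x.$$
A surface close to $C$ is holomorphic exactly when the $(2,0)$-form vanishes on it. The map $\xi\mapsto\theta$ identifies the normal bundle of $C$ with its canonical bundle, and \eqref{eq-linearized} is the linearized equation. Its left side is a Cauchy--Riemann operator on a line bundle of degree $-2$, so it is injective with two dimensional cokernel. By Stokes' theorem the cokernel is $\cV_C^*$. Thus $\ell_C(v)$ is the obstruction to deforming $C$ in the direction $v$.

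We call the family \emph{regular} if at every $x\in Y$ the map
\begin{equation}\label{eq-regular}
\bigoplus_C\ell_C:T_xY\to\bigoplus_C\cV_C^*
\end{equation}
is onto, where $C$ runs over the irreducible internal curves. In a regular family, the locus where $r$ given classes are represented by distinct irreducible internal curves is a smooth submanifold of codimension $2r$. Its tangent space is the common kernel of their obstruction maps.

\begin{lemma}\label{lem-generic}
Every family has arbitrarily small regular perturbations.
\end{lemma}

\begin{proof}
We allow perturbations supported in the closure of $\{3<|b|<R_0\}\times O$. By the Sard--Smale theorem it suffices to show that \eqref{eq-regular} becomes onto when these are added to $T_xY$. Suppose that $b$ is in the open annulus and $C$ meets $O$. A perturbation near a point of $C$ lying on no other internal curve changes $\Omega_x|_C$ arbitrarily near that point. So it realizes any element of $\cV_C^*$ and does not affect the other curves. Along all remaining curves the data agree to first order with the algebraic family. There the parallel functions are the constants and $\ell_C$ is the derivative of the period. These curves have linearly independent classes, so their maps $\ell_C$ are jointly onto by \eqref{eq-period}.
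\end{proof}

Let $\Gamma$ be a connected component of the union of the internal curves. Restriction identifies $\cV_\Gamma$ with $\cV_C$ for each $C\subset\Gamma$. Any $\alpha\in\Phi(x)$ is a combination $\sum n_CC$ of the curves in one such $\Gamma$, and we define
$$\ell_\alpha=\sum n_C\,\ell_C:T_xY\to\cV_\Gamma^*.$$
In a regular family, the maps $\ell_\alpha$ of linearly independent roots are jointly onto.

\subsection{The local structure}

For a set of roots $I$ we write $\Delta_I=\bigcap_{\alpha\in I}\Delta_\alpha$. The rank of $I$ is the dimension of its linear span.

\begin{proposition}\label{prop-local}
A regular family has the following properties.
\begin{itemize}
\item (Smoothness) Each $\Delta_\alpha\subset Y$ is a closed $C^1$ submanifold of codimension two, with tangent space $\ker\ell_\alpha$.
\item (Cleanness) Let $I\subset\Phi(x)$, and let $I_0\subset I$ be a basis of its span. Near $x$, the set $\Delta_I$ equals the transverse intersection $\Delta_{I_0}$.
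\item (Complex linearity) There are continuous Euclidean norms $|\cdot|_\alpha$ on the normal bundles of the $\Delta_\alpha$ with the following property. For all $x$ and $I\subset\Phi(x)$, the space $T_xY/T_x\Delta_I$ has a complex structure for which each $|\cdot|_\alpha$ with $\alpha\in I$ is the absolute value of a complex linear form. Over $|b|\leq3$, the norm $|\cdot|_\alpha$ is the absolute value of the derivative of the period.
\item (Transversality) There is a constant $C_0$ such that, whenever $I\subset\Phi(x)$ has rank at most two, every $\dot b\in B$ lifts to a vector $(\dot b,\dot p)\in T_x\Delta_I$ with $|\dot p|\leq C_0|\dot b|$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: continuity of the obstruction maps.} Let $x_n\to x$. Let $\Gamma_n$ be a connected component of the union of the internal curves at $x_n$, and let $f_n\in\cV_{\Gamma_n}$ have $\max|f_n|=1$. Pass to a subsequence along which the classes of the components of $\Gamma_n$ are constant and Lemma \ref{lem-compact} applies. By Lemma \ref{lem-internal}, each component converges to the unique internal divisor in its class, and the whole limit lies in one connected component $\Gamma$ at $x$. The graphs of distinct elements of $\cV_\Gamma$ are disjoint, and the limit curve in $\Gamma\times\bC$ is connected. So it lies in the graph of a single nonzero $f\in\cV_\Gamma$. Gromov convergence implies convergence as currents. Hence
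\begin{equation}\label{eq-continuity}
\ell_\alpha(v)(f_n)\to\ell_\alpha(v)(f)
\end{equation}
for every vector $v$ and every root $\alpha$ supported on $\Gamma_n$. Since $\ell_\alpha$ is onto at $x$, it follows that $\ker\ell_\alpha$ is continuous along $\Delta_\alpha$.

\emph{Step 2: a uniform bound.} Fix $\alpha$ and an index $i$ with $\alpha\cdot E_i=\pm1$. Let $\Delta^\circ_\alpha\subset\Delta_\alpha$ be the open subset where there is just one irreducible internal curve $C$. It is a smooth submanifold with tangent space $\ker\ell_\alpha$. We claim that its tangent vectors satisfy
\begin{equation}\label{eq-bound}
|\dot p_i|\leq C_1\Big(|\dot b|+\sum_{j\neq i}|\dot p_j|\Big)
\end{equation}
for a constant $C_1$ depending only on the family. If $C$ is contracted in $\bar X$, then $\alpha=\pm(E_i-E_j)$ and $\dot p_i=\dot p_j$. Otherwise the blown-up points are distinct, and a path in $\Delta_\alpha^\circ$ gives a smooth family of holomorphic maps $u_s:S^2\to\bar X$.

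Near the $j$th point choose holomorphic coordinates $(z,w)$ with $\bar D=\{w=0\}$ and $\Omega=(1+O(w))\,dw\wedge dz/w$. The curves lift to $X_p\setminus D$, so along them $z=p_j(s)+w\zeta$ with $\zeta$ smooth. Hence $\theta=-\dot p_j\,dw/w$ up to a smooth form. Integrating \eqref{eq-stokes} over the complement of $u^{-1}(\bar D)$, we get
$$2\pi\sum_j\ \sum_{u(y)=p_j}m_y\,\im\big(f(y)\,\dot p_j\big)=\pm\re\int_{S^2}f\,u^*\partial_{\dot b}\Omega_{J_b}.$$
Here $m_y>0$ is the local intersection number with $\bar D$, and for fixed $j$ these numbers add up to $|\alpha\cdot E_j|$. For $j=i$ there is a single point $y$, with $m_y=1$. Choose $f$ with $|f(y)|=1$ and $\im(f(y)\dot p_i)=|\dot p_i|$. The area of $u$ is fixed, so $f$ is uniformly bounded by \eqref{eq-harnack}. The form $\partial_{\dot b}\Omega_{J_b}$ is supported in $\bar O$ and is bounded by a constant times $|\dot b|$. This gives \eqref{eq-bound}.

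\emph{Step 3: smoothness.} By triangularity there is an index $i$ as in Step 2. By Proposition \ref{prop-graph}, each component of $\Delta_\alpha$ is the graph of a continuous function $g$ of the other coordinates. The closed set $\Delta_\alpha\setminus\Delta_\alpha^\circ$ lies in finitely many smooth submanifolds of codimension four in $Y$. So its projection $\Sigma$ to the domain of $g$ is closed and has Hausdorff codimension at least two. Off $\Sigma$ the function $g$ is smooth, with bounded derivative by \eqref{eq-bound}. By Step 1 its derivative extends continuously across $\Sigma$, and the graph of the extension is $\ker\ell_\alpha$. Almost every line segment misses $\Sigma$. Integrating along segments shows that $g$ is $C^1$ with this derivative. In particular \eqref{eq-bound} holds on all of $\Delta_\alpha$.

\emph{Step 4: cleanness.} Let $\Pi$ be a simple system for the root system $\Phi(x)\cap\bR I$. Each element of $I$ is an integral combination of elements of $\Pi$. Since each $Q(x')$ is a lattice,
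$$\Delta_\Pi\subset\Delta_I\subset\Delta_{I_0}.$$
Near $x$ the outer sets are transverse intersections, and so are $C^1$ submanifolds of the same dimension. Hence they agree near $x$.

\emph{Step 5: complex linearity.} The map $\ell_\alpha$ identifies the normal plane of $\Delta_\alpha$ with $\cV_\Gamma^*$. Let $K_{\alpha\beta}\subset\Delta_\alpha\cap\Delta_\beta$ be the set where $\alpha$ and $\beta$ are supported on the same $\Gamma$. By Step 1 it is closed, and by \eqref{eq-continuity} the resulting identification of the two normal bundles over it is continuous.

Order the roots and choose the inner products one at a time. The one for $\alpha$ is prescribed over $|b|\leq3$, where $\cV_\Gamma=\bC$, and over $K_{\alpha\beta}$ for the earlier roots $\beta$. These prescriptions agree on overlaps, and they extend over $\Delta_\alpha$ by Tietze's theorem. At each $x$ we thus have one inner product on each $\cV_\Gamma^*$. Orienting these planes makes the target of \eqref{eq-regular} a complex vector space on which every $\ell_\alpha$ is complex linear. Its quotient by the common kernel of the $\ell_\alpha$ with $\alpha\in I$ is $T_xY/T_x\Delta_I$.

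\emph{Step 6: transversality.} For rank one, use \eqref{eq-bound} and move only $p_i$. For rank two, take $\alpha,\beta$ and $i$ as in Definition \ref{def-triangular}(2), and $j$ with $\beta\cdot E_j=\pm1$. The roots in the plane $\bR I$ form a system of type $A_1\times A_1$ or $A_2$, and any two independent ones generate the others over $\bZ$. So $\Delta_I=\Delta_\alpha\cap\Delta_\beta$. Given $\dot b$, first choose $\dot p_j$ to make the vector tangent to $\Delta_\beta$. Then choose $\dot p_i$ to make it tangent to $\Delta_\alpha$. It stays tangent to $\Delta_\beta$ by Proposition \ref{prop-graph}(1). Both choices are bounded by \eqref{eq-bound}.
\end{proof}

\section{A Lefschetz property}\label{s-lefschetz}

We fix a regular family and write $\Delta=\bigcup\Delta_\alpha\subset Y$. Sums over roots contain one of each pair $\pm\alpha$.

\subsection{Distance functions}

We need smooth functions measuring the distance to the $C^1$ submanifolds $\Delta_\alpha$. Near $\Delta_\alpha$ there is a $C^1$ function $F_\alpha$ with values in $\bC$ such that
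\begin{itemize}
\item $F_\alpha^{-1}(0)=\Delta_\alpha$, and $|dF_\alpha(v)|=|v|_\alpha$ along $\Delta_\alpha$,
\item $F_\alpha$ is smooth off $\Delta_\alpha$, and its second derivatives are $o(1/|F_\alpha|)$ as one approaches $\Delta_\alpha$, locally uniformly,
\item $F_\alpha$ is independent of $b$ for $|b|\leq2$.
\end{itemize}
Indeed, each component of $\Delta_\alpha$ is a graph, so it deformation retracts to its part over $|b|\leq3$. There it is the zero set of a period. The derivative of this period therefore extends to an isometric trivialization of the normal bundle. This is a Whitney $1$-jet along $\Delta_\alpha$. Its Whitney extension has the first two properties \cite[Chapter VI]{Stein}. Patching it with the period, by a cutoff in $2<|b|<3$, gives the third property and preserves the others.

Let $r_\alpha$ be a smooth positive function on $Y\setminus\Delta_\alpha$ which equals $|F_\alpha|$ near $\Delta_\alpha$ and is independent of $b$ for $|b|\leq2$.

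\subsection{The index estimate}

Fix $\delta>0$ with $\delta C_0<1$, and consider the proper function
$$h(b,p)=|b|^2+\delta\sqrt{1+|p|^2}.$$
Applying the transversality property with $\dot b=b$, we find that
\begin{equation}\label{eq-no-crit}
dh|_{T_x\Delta_I}\neq0\quad\text{if }|b|\geq1\text{ and }I\subset\Phi(x)\text{ has rank at most two.}
\end{equation}
This includes $I=\emptyset$. For $\epsilon>0$ define on $Y\setminus\Delta$
$$h_\epsilon=h-\sum_\alpha\big(\epsilon\log r_\alpha+\sqrt{\epsilon r_\alpha}\big).$$

\begin{lemma}\label{lem-index}
Given $R$, the following holds for all small $\epsilon$. At every critical point of $h_\epsilon$ with $h\leq R$ and $|b|\geq1$, the Hessian is negative definite on a subspace of dimension three.
\end{lemma}

\begin{proof}
Suppose it fails at critical points $x_n$ of $h_{\epsilon_n}$, with $\epsilon_n\to0$. We pass to subsequences freely, and assume $x_n\to x$. At $x_n$ we have
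\begin{equation}\label{eq-critical}
dh=\sum_\alpha\Big(\frac{\epsilon_n}{r_\alpha}+\frac12\sqrt{\frac{\epsilon_n}{r_\alpha}}\Big)\,dr_\alpha,
\end{equation}
and the $dr_\alpha$ are bounded. Let $d_n=\min_\alpha r_\alpha(x_n)$.

We first show that $d_n/\epsilon_n$ is bounded away from zero. Suppose it tends to zero. Let $I\subset\Phi(x)$ be the nonempty set of roots for which $r_\alpha(x_n)/d_n$ stays bounded, and for these let $c_\alpha=\lim F_\alpha(x_n)/d_n\in\bC^*$. Multiplying \eqref{eq-critical} by $d_n/\epsilon_n$ and passing to the limit gives
$$\sum_{\alpha\in I}\re\frac{dF_\alpha(v)}{c_\alpha}=0\quad\text{for all }v\in T_xY.$$
By cleanness there are points $y_n\in\Delta_I$ at distance $O(d_n)$ from $x_n$. The vector $v=\lim(x_n-y_n)/d_n$ satisfies $dF_\alpha(v)=c_\alpha$ for every $\alpha\in I$. For this $v$ the sum is the number of elements of $I$, a contradiction.

Now let $I\subset\Phi(x)$ be the set of roots for which $r_\alpha(x_n)/\epsilon_n$ stays bounded, and let $c_\alpha=\lim F_\alpha(x_n)/\epsilon_n\in\bC^*$. The terms of \eqref{eq-critical} with $\alpha\notin I$ tend to zero. In the limit, $dh$ vanishes on $\bigcap_{\alpha\in I}\ker dF_\alpha=T_x\Delta_I$. By \eqref{eq-no-crit} the rank $r$ of $I$ is at least three.

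Put $\Psi(z)=-\log|z|-|z|^{1/2}$. By the estimate on the second derivatives of $F_\alpha$, the Hessians of $\epsilon_nh_{\epsilon_n}$ at $x_n$ converge to the Hessian $q$ at $v=0$ of
$$v\mapsto\sum_{\alpha\in I}\Psi\big(c_\alpha+dF_\alpha(v)\big).$$
The form $q$ descends to $T_xY/T_x\Delta_I$. By Proposition \ref{prop-local} this is a complex vector space of dimension $r$, on which each $dF_\alpha$ is complex linear or antilinear. The function $\Psi$ is strictly superharmonic on $\bC^*$. Hence $q(v)+q(\sqrt{-1}\,v)<0$ for all nonzero $v$ in the quotient. A real subspace on which $q\geq0$ therefore contains no complex line, and has dimension at most $r$. So $q$ is negative definite on a subspace of dimension $r\geq3$. The same then holds at $x_n$ for large $n$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm-lefschetz}}

Let $S$ be a disc of dimension $k\in\{1,2\}$, and let $s\mapsto(J_s,p(s))$ be a map $(S,\partial S)\to(\cU,T^{reg})$. We may assume that it is smooth and that $J_s=J_{st}$ near $\partial S$. Identify $S/\partial S$ with a round sphere in $B=\bR^{k+1}$, sending $\partial S$ to the origin. If the sphere is large, then $J_s=J_{st}$ on its part with $|b|\leq4$. Since $\cJ$ is contractible, $J_s$ extends to a family over $B$. By Lemma \ref{lem-generic} and the openness of $\cU$ we may take the family to be regular. Our map now factors through a map $\iota:S\to Y\setminus\Delta$ with $\iota(\partial S)\subset\{b=0\}$.

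Choose $R$ with $h<R-2$ on $\iota(S)$. For small $\epsilon$, Lemma \ref{lem-index} applies, $h_\epsilon<R-2$ on $\iota(S)$, and $h_\epsilon\geq h-1$ on $\{h\leq R\}$. Since $h_\epsilon$ tends to $+\infty$ along $\Delta$, the set
$$K=\{h\leq R,\ h_\epsilon\leq R-2\}$$
is a compact subset of $\{h<R\}\setminus\Delta$. It contains $\iota(S)$ and is preserved by the downward Euclidean gradient flow of $h_\epsilon$.

For $|b|\leq2$ the function $h_\epsilon-|b|^2$ is independent of $b$. So in this region the flow contracts $b$ to zero, and all critical points have $b=0$. After a $C^2$-small perturbation of $h_\epsilon$ supported in $|b|>2$, the other critical points in $K$ are nondegenerate and have index at least three. The trajectories converging to them form finitely many submanifolds of codimension at least three, disjoint from $\{|b|\leq2\}$. Perturb $\iota$ relative to $\partial S$ so that it avoids them.

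Every point of $\iota(S)$ now flows into the open set $\{|b|<1\}$ and stays there. By compactness the whole disc does so in finite time, while its boundary stays in $\{b=0\}$. Over $|b|<1$ the space $Y\setminus\Delta$ maps into $T^{reg}$ by Proposition \ref{prop-graph}(3). So our map is homotopic, as a map of pairs, to a map into $T^{reg}$. \qed

\section{Computation of the mapping class groups}\label{s-proofs}

We use the following description of the connecting maps of \eqref{eq-fiber}. Let $\psi_s\in\Diff_c(M)$ be parametrized by a disc, and symplectic over its boundary. Let $I_s\in\cA_c(M)$ be $\omega$-tame structures with $I_s=\psi_{s*}J_o$ over the boundary. Then $\psi_s^*I_s$ is a sphere in $\cA$, tamed by the forms $\psi_s^*\omega$, and the connecting map sends it to the boundary values of $\psi$.

\begin{proof}[Proof of Theorem \ref{thm-main}]
By Theorem \ref{thm-lefschetz}, the map $\pi_1(T^{reg})\to\pi_1(\cU)$ is an isomorphism and $\pi_2(T^{reg})\to\pi_2(\cU)$ is onto.

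\emph{Surjectivity.} Let $\psi\in\Symp_c(M)$ act trivially on homology. Join $J_o$ to $\psi_*J_o$ by a path $I_s$ of $\omega$-tame structures in $\cA_c(M)$. Proposition \ref{prop-lift} gives a path $\psi_s$ from the identity to $\psi$ and a loop $x$ in $\cU$ such that the loop $\psi_s^*I_s$ is homotopic to $J_{x(s)}$. The loop $x$ is homotopic to a loop in $T^{reg}$, and by Proposition \ref{prop-tame} this homotopy maps to $\cA$. So $[\psi]$ is in the image of $\rho$.

\emph{Injectivity.} Let $p(s)$ be a loop in $T^{reg}$ with trivial monodromy. By exactness in \eqref{eq-fiber}, there is a based loop $\psi_s$ in $\Diff_c(M)$ such that $\psi_{s*}J_{p(s)}$ bounds a disc in $\cA$. By Proposition \ref{prop-lift} the loop $p$ bounds a disc in $\cU$, and hence one in $T^{reg}$.

We turn to the numbered assertions. The group $\pi_1(\cP^{reg})$ is generated by meridians of the hyperplanes. Near a general point of a hyperplane the family is the simultaneous resolution of the smoothing of a node, so the monodromy of a meridian is the square of the Dehn twist in the vanishing cycle \cite{SeidelLectures}. This gives (1).

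The group $H_1(\cP^{reg};\bZ)$ is free abelian on the set of hyperplanes. In case (m) a class $a$ of square $-2$ gives infinitely many hyperplanes, namely those of the classes $a+nF$. If there is no such class then $\cP^{reg}=\cP$. This gives (2).

For (3), let $\psi_s$ be a based loop in $\Symp_c(M)$, and fill the loop $\psi_{s*}J_o$ by a disc $I_s$ of $\omega$-tame structures. Proposition \ref{prop-lift} extends $\psi_s$ over the disc so that the sphere $\psi_s^*I_s$ comes from $\pi_2(\cU)$. The space $\cP^{reg}$ is aspherical, by Deligne \cite{Deligne} in finite type and by Paolini and Salvetti \cite{PS} in affine type. Hence $\pi_2(\cU)=0$. The sphere is therefore trivial, and so is its image $[\psi_s]\in\pi_1\Symp_c(M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ADE}]
The Artin group is $\pi_1(\cP^{reg}/W)$ \cite{Brieskorn}, and the homomorphism $\sigma$ in the statement is the monodromy of the semiuniversal deformation. By \S\ref{ss-ADE-models} our family is the pullback of this deformation. So $\sigma$ and $\rho$ send each meridian in $\cP^{reg}$ to the same squared Dehn twist, and they agree on $\pi_1(\cP^{reg})$.

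Here $H_2(M;\bZ)=Q$ is the root lattice, and $Q^*/Q$ is the first homology of the link of the singularity. A compactly supported diffeomorphism acts trivially on the latter. The group $O(Q)$ is the semidirect product of $W$ with the group of diagram automorphisms, and the diagram automorphisms act faithfully on $Q^*/Q$. So $\pi_0\Symp_c(M)$ acts on $Q$ through $W$, and the Dehn twists act by the simple reflections. Thus $\sigma$ maps the extension
$$1\to\pi_1(\cP^{reg})\to\pi_1(\cP^{reg}/W)\to W\to1$$
to the extension
$$1\to\cI(M)\to\pi_0\Symp_c(M)\to W\to1.$$
It is the identity on $W$, and an isomorphism on the kernels by Theorem \ref{thm-main}. Hence it is an isomorphism.
\end{proof}

\section{Future work}

The restriction to $\pi_0$ and $\pi_1$ comes from the transversality property in Proposition \ref{prop-local}, which we know only in rank at most two.

\begin{question}
Are the components of $\Symp_c(M)$ weakly contractible for all $M$ in Theorem \ref{thm-main}?
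\end{question}

For a non-exact deformation of a cluster manifold of positive type, we expect Theorem \ref{thm-main} to hold with only the hyperplanes of the classes of zero symplectic area removed. It would also be interesting to allow $\bar D$ to be a smooth cubic. The first missing ingredient is an analogue of Theorem \ref{thm-base} for its complement. That case would cover the Milnor fibers of simple elliptic singularities, and would be a step towards the closed del Pezzo surfaces of degree at most three.

\end{document}
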